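\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Higher Chow groups in negative weight]{On higher Chow groups of negative weight over a finite field and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a separated scheme $X$ of finite type over a finite field, we compute $\CH_{-3}(X,5)$ and infinitely many other higher Chow groups of negative weight. The main step is that $K_n^M(F)$ is torsion for $n\ge 2^d-1$ when $F$ has transcendence degree $d\ge2$ over a finite field. We also compute $\CH_{-1}(X,1)$ and $\CH_{-2}(X,3)$ for schemes over $\Z$.
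\end{abstract}
\maketitle

\section{Introduction}
Let $\F_q$ be a finite field of characteristic $p$. For a separated scheme $X$ of finite type over $\F_q$, we write $H_i^\BM(X,\Z(j))=\CH_j(X,i-2j)$ for Bloch's higher Chow group, indexed by dimension, and we put $\cO(X)=H^0(X,\cO_X)$. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be connected, separated and of finite type over $\F_q$. Suppose that $j\le-1$ and
\begin{equation}\label{range}
i-2j\ \ge\ 3\cdot 2^{\,i-j-1}-4 .
\end{equation}
Then $H_i^\BM(X,\Z(j))$ is torsion. It is zero if $i\le-2$, or if $i=-1$ and $X$ is not proper. If $X$ is proper and $i=-1$, the pushforward
\[
H_{-1}^\BM(X,\Z(j))\to H_{-1}^\BM(\Spec\cO(X),\Z(j))\cong\Z/(|\cO(X_{\rm red})|^{-j}-1)
\]
is an isomorphism.
\end{thm}

Kondo and Yasuda \cite[Theorem 1.1]{KY}, generalizing Akhtar \cite{Ak}, proved this for $i=-1$ and $j=-1,-2$. They obtained all $i,j\le-1$ from Parshin's conjecture, and their argument is unconditional when $i-j\le1$ (see \cite[\S2]{Ko}). For smooth proper $X$, Hiranouchi and Sugiyama \cite{HS} determine the groups with $i,j\le -1$ up to a uniquely divisible summand.

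Condition \eqref{range} holds for all $i,j\le-1$ with $i-j\le3$, except for $(i,j)=(-1,-4)$. In particular it covers $H_{-1}^\BM$ for $j\ge-3$ and $H_{-2}^\BM$ for $j\ge-5$. For each value of $i-j$ it excludes only finitely many $j\le -1$. We do not reach the whole conjectured range; Section~\ref{rest} says what is missing.

The proof rests on the next theorem. Bass and Tate \cite{BT} asked whether the same holds for all $n>d$.

\begin{thm}\label{milnor}
Let $F$ have transcendence degree $d\ge2$ over $\F_p$, and let $n\ge2^d-1$. Then $K_n^M(F)$ is torsion. It is zero if $d\ge3$.
\end{thm}

We also extend the theorem of Kondo and Yasuda to arithmetic schemes, where real points contribute.

\begin{thm}\label{arith}
Let $X$ be connected, separated and of finite type over $\Z$, with $X_\Q\ne\emptyset$. Then $H_{-1}^\BM(X,\Z(-1))=0$ and $H_{-1}^\BM(X,\Z(-2))\cong(\Z/2)^c$, where $c$ is the number of compact connected components of $X(\mathbb R)$.
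\end{thm}

To prove Theorem~\ref{milnor} we view a real functional on $K_n^M$ as a function of $n$ sections of a line bundle. Each relation $\sum_{i=0}^nx_iy_i=0$ gives a linear equation for this function. Over a large finite field the terms of the equation are almost orthogonal, so they vanish. Proving vanishing by a spectral gap is the idea of Garland's method \cite{Ga}. Obtaining the gap from the Lang--Weil estimate is in the spirit of Tao's algebraic regularity lemma \cite{Ta}, and our use of chains of lines follows \cite[IV.4]{Kol}. Section~\ref{fields} uses Suslin's semilocal simplices \cite{Su}, whose relation to Milnor $K$-theory was studied by Garkusha \cite{Gk}. For the group next to the Milnor degree, compare \cite{Bo}. The real part of Theorem~\ref{arith} is modelled on \cite{CI}. We use the Rost--Voevodsky theorem in the integral statements.

Throughout, $k$ is an algebraic closure of $\F_q$.

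\section{Families of lines over a finite field}
A dominant morphism of irreducible varieties is called \emph{primary} if its generic fibre is geometrically irreducible. Composites of primary morphisms are primary.

Let $Z$ be smooth over $k$ and put $P=Z\times\PP^1$. Let $e:P\to\PP^N$ be a smooth morphism that embeds each $\{z\}\times\PP^1$ as a line. For a morphism $h:C\to\PP^N$ with $C$ smooth, put
\[
C^+=(C\times_{\PP^N}P)\times\PP^1,\qquad h^+(c,z,t,t')=e(z,t').
\]

\begin{lem}\label{chains}
Let $C$ be irreducible and let $C'$ be a component of $C^+$.
\begin{enumerate}
\item If $h$ is not dominant, then $\dim \overline{h^+(C')}>\dim\overline{h(C)}$.
\item If $h$ is dominant, then $h^+:C'\to\PP^N$ is primary.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $Z$ is irreducible.

(1) Write $C'=C''\times\PP^1$ and $S=\overline{h(C)}$. As $C''$ dominates $C$, we have $S\subset\overline{h^+(C')}$. Suppose that equality holds. Let $E$ be the closure of the image of $C''$ in $P$. Through a general point, $E$ contains a component of the fibre of $e$. So $E$ is a component of $e^{-1}(S)$. Let $T\subset Z$ be the closure of its projection. Then $E\subset T\times\PP^1\subset e^{-1}(S)$, so $E=T\times\PP^1$.

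The bundle $\ker(de)$ is tangent to $E$ at general points, hence at all smooth points. Let $z$ be a smooth point of $T$. Along $\{z\}\times\PP^1$, the normal bundle of $E$ is therefore a quotient of the ample bundle $e^*T_{\PP^N}$. But it is trivial of positive rank, a contradiction.

(2) Let $\tilde P\to\PP^N$ be finite and surjective, with $\tilde P$ normal and irreducible. The preimage in $\tilde P$ of any line is connected \cite[Theorem 2.1]{FL}. So $\tilde P\times_{\PP^N}P\to Z$ is proper with geometrically connected fibres. Its source is normal, because $e$ is smooth. Hence the source is irreducible and the morphism is primary.

First take for $\tilde P$ the normalization of $\PP^N$ in $k(P)$. The finite map $\tilde P\times_{\PP^N}P\to P$ has a section, so it has degree one. Thus $e$ is primary, and $C\times_{\PP^N}P$ is irreducible. Next take for $\tilde P$ the normalization of $\PP^N$ in $k(C)$. Both arrows in
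\[
C\times_{\PP^N}P\to\tilde P\times_{\PP^N}P\to Z
\]
are primary. Multiply by $\PP^1$ and compose with $e$.
\end{proof}

Below, $Q$ tends to infinity through powers of $q$, and $\|f\|^2=\sum_x f(x)^2$.

\begin{lem}\label{gap}
Let $Z\to B$ be a morphism of schemes of finite type over $\F_q$. Let $e:Z\times\PP^1\to B\times\PP^N$ be a smooth $B$-morphism of relative dimension $\rho$ that embeds each $\{z\}\times\PP^1$ as a line. Then
\[
\sum_{z\in Z_b(\F_Q)}\Big(\sum_{t\in\PP^1(\F_Q)}f(e(z,t))\Big)^2=o(Q^{\rho+1})\,\|f\|^2,
\]
uniformly in $b\in B(\F_Q)$ and in the functions $f:\PP^N(\F_Q)\to\mathbb R$ of sum zero.
\end{lem}
\begin{proof}
The left side is $Q^{\rho+1}\langle Tf,f\rangle$, where $T$ is the positive semidefinite matrix
\[
T(x,x')=Q^{-\rho-1}\#\{(z,t,t'):e(z,t)=x,\ e(z,t')=x'\}.
\]
Put $m=N+1$. Apply the operation $C\mapsto C^+$ for $Z_b$ to a point $x$, $m$ times. This gives a smooth scheme $C_x\to\PP^N$ of dimension $m(\rho+1)$, and $Q^{m(\rho+1)}T^m(x,x')$ counts its rational points over $x'$. By Lemma~\ref{chains}, every geometric component of $C_x$ is primary over $\PP^N$. A component with a rational point is geometrically irreducible.

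The $C_x$ form a family of finite type as $b$ and $x$ vary. By constructibility, their components are uniformly bounded in number and degree. So are the loci in $\PP^N$ over which a component fails to have geometrically irreducible fibres of the generic dimension. The Lang--Weil estimate \cite{LW} now shows that each row of $T^m$ is within $O(Q^{-1/2})$ of a constant row in the $\ell^1$-norm.

Let $\Pi$ be the orthogonal projection onto the functions of sum zero. Then $\Pi T^m\Pi$ has norm $O(Q^{-1/2})$ for the sup norm. Being symmetric, it satisfies the same bound for the $\ell^2$-norm. For $f$ of sum zero and norm one, Jensen's inequality gives $\langle Tf,f\rangle^m\le\langle T^mf,f\rangle=O(Q^{-1/2})$.
\end{proof}

\section{Quadratic relations and symbols}\label{rel}
Let $L$ be a field containing $k$, and let $n\ge2$. Let $W,W'\subset L$ be finite-dimensional $k$-subspaces with $WW\subset W'$. Let $E$ be the quadratic space over $k$ with hyperbolic basis $X_0,Y_0,\dots,X_n,Y_n$. Let $\cR$ be the scheme of linear maps $r:E\to W$ such that
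\[
\sum_{i=0}^n r(X_i)\,r(Y_i)=0\quad\text{in }W'.
\]
The orthogonal group of $E$ acts on $\cR$.

A totally isotropic $n$-dimensional subspace $\sigma\subset E$ is \emph{regular} for $r$ if $r(\sigma^\perp)W=W'$. A \emph{flag} is a pair $A\subset\Lambda$ of totally isotropic subspaces of dimensions $n-1$ and $n+1$. It is \emph{good} for $r$ if $r$ is injective on $\Lambda$ and every $\sigma$ with $A\subset\sigma\subset\Lambda$ is regular. This is an open condition on $(r,A,\Lambda)$. Let $\cR^\circ\subset\cR$ be the open set where all flags spanned by basis vectors are good.

A \emph{face} is a set $\sigma$ of $n$ basis vectors containing no pair $X_i,Y_i$. Evaluation on $\sigma$ gives a map $p_\sigma:\cR\to W^n$. By the Jacobian criterion, $p_\sigma$ is smooth of relative dimension
\[
\rho=(n+2)\dim W-\dim W'
\]
wherever $\sigma$ is regular. By symmetry the open set $U=p_\sigma(\cR^\circ)$ does not depend on $\sigma$. It is stable under permuting and scaling the entries.

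\begin{prop}\label{closure}
Let $x_i^0,x_i^1\in W$ for $1\le i\le n$. Suppose that $(x_1^{\epsilon_1},\dots,x_n^{\epsilon_n})\in U$ for all $\epsilon\in\{0,1\}^n$. Then $\{x_1^0/x_1^1,\dots,x_n^0/x_n^1\}$ is torsion in $K_n^M(L)$.
\end{prop}
\begin{proof}
Let $\psi:K_n^M(L)\to\mathbb R$ be a homomorphism. Regard it as an alternating function on $(W\setminus0)^n$. It is invariant under scaling each entry, because $k^\times$ is torsion.

Choose bases of $W$ and $W'$, and enlarge $q$. We may then assume that all the data are defined over $\F_q$ and that the $2^n$ given tuples lie in $S=p_\sigma(\cR^\circ(\F_Q))$. We show that, for large $Q$, the restriction $\psi|_S$ is a sum of functions each independent of one entry. Taking the difference in every entry then gives $\psi\{x_1^0/x_1^1,\dots,x_n^0/x_n^1\}=0$, which proves the proposition.

Let $f$ be the component of $\psi|_S$ orthogonal to all such sums, extended by zero to $W(\F_Q)^n$. It is alternating and invariant under scaling, and its sum over any one entry is zero. By antisymmetrization, $\psi-f=\delta g$ on $S$ for an alternating function $g$ of $n-1$ entries. Here $\delta g=\sum_i(-1)^ig(\dots,\hat x_i,\dots)$.

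For $r\in\cR^\circ$ put $u_i=r(X_i)r(Y_i)$. The elements $-u_i/u_0$ with $i\ge1$ sum to $1$, so their symbol is zero \cite[Lemma 1.3]{Mi}. Expanding the symbol gives $\sum_\tau\pm\psi(p_\tau(r))=0$, the sum being over all faces. The function $\delta g$ satisfies the same equation, since $\delta\delta=0$. Writing $f_\tau=f\circ p_\tau$, we obtain
\begin{equation}\label{eqn}
\sum_\tau\pm f_\tau=0\quad\text{on }\cR^\circ(\F_Q).
\end{equation}
From now on all sums are over $\F_Q$-points. Each fibre of $p_\tau|_{\cR^\circ}$ over $S$ is smooth and has a rational point. So the Lang--Weil estimate gives
\begin{equation}\label{size}
\tfrac12Q^\rho\|f\|^2\le\sum_{\cR^\circ}f_\tau^2\le O(Q^\rho)\|f\|^2 .
\end{equation}
We claim that $\sum_{\cR^\circ}f_\sigma f_\tau=o(Q^\rho)\|f\|^2$ for $\sigma\ne\tau$. Together with \eqref{eqn} and \eqref{size}, this forces $f=0$ for large $Q$.

By symmetry we may assume that $\sigma=\{X_1,\dots,X_n\}$ and that $X_n,Y_0\notin\tau$. For $c\in\F_Q$ consider the isometry
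\[
X_n\mapsto X_n+cX_0,\qquad Y_0\mapsto Y_0-cY_n,
\]
which fixes the other basis vectors. This action of $\F_Q$ preserves $f_\tau$. Let $\bar f_\sigma$ be the average of $f_\sigma$ over the action.

Apply Lemma~\ref{gap} with $B=W^{n-1}$, $Z=\cR^\circ$ and
\[
e(r,(a:b))=\big(r(X_1),\dots,r(X_{n-1}),[\,r(aX_n+bX_0)\,]\big).
\]
Since the flag $\langle X_1,\dots,X_{n-1}\rangle\subset\langle X_0,\dots,X_n\rangle$ is good, $e$ is smooth of relative dimension $\rho+2$ and embeds each $\{r\}\times\PP^1$ as a line. Sum the resulting estimate over $B$, and remove the term $(a:b)=(0:1)$ using \eqref{size}. This gives
\[
\sum_{\cR^\circ}\bar f_\sigma^{\,2}=o(Q^\rho)\|f\|^2 .
\]

Let $\tilde\cR$ be the union of the $\F_Q$-orbits that meet $\cR^\circ(\F_Q)$. The face $\sigma$ is regular on $\tilde\cR$, so $\sum_{\tilde\cR}f_\sigma^2=O(Q^\rho)\|f\|^2$. Each orbit has $Q$ points, of which only $O(1)$ lie outside $\cR^\circ$. Hence $\sum_{\tilde\cR\setminus\cR^\circ}f_\tau^2=O(Q^{\rho-1})\|f\|^2$, and the sums of $\bar f_\sigma^{\,2}$ and $f_\tau^2$ over $\tilde\cR$ are at most twice those over $\cR^\circ$. The claim follows by applying the Cauchy--Schwarz inequality to both terms of
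\[
\sum_{\cR^\circ}f_\sigma f_\tau=\sum_{\tilde\cR}\bar f_\sigma f_\tau-\sum_{\tilde\cR\setminus\cR^\circ}f_\sigma f_\tau .\qedhere
\]
\end{proof}

Put $\Lambda^+=\langle X_0,X_1,\dots,X_n\rangle$ and $\Lambda^-=\langle Y_0,X_1,\dots,X_n\rangle$. For $1\le i\le n$, let $A_i$ be the span of the $X_l$ with $l\ne0,i$.

\begin{lem}\label{borel}
If the $2n$ flags $A_i\subset\Lambda^\pm$ are good for $r\in\cR$, then $(r(X_1),\dots,r(X_n))$ lies in $U$.
\end{lem}
\begin{proof}
Write $v^*$ for the hyperbolic partner of a basis vector $v$. Let $G$ be the connected unipotent group generated by the isometries
\[
Y_i\mapsto Y_i+cv,\qquad v^*\mapsto v^*-cX_i\qquad(i\ge1,\ v\in\Lambda^+\cup\Lambda^-\text{ a basis vector},\ v\neq X_i).
\]
It fixes $X_1,\dots,X_n$ and is normalized by the diagonal torus. By Borel's fixed point theorem, the closure of the $G$-orbit of a coordinate flag contains a coordinate flag fixed by $G$.

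A $G$-stable totally isotropic coordinate subspace contains no $Y_i$ with $i\ge1$, since it would then contain both $X_0$ and $Y_0$. If it contains $X_0$ or $Y_0$, it contains $X_1,\dots,X_n$. So the fixed flags are the $A_i\subset\Lambda^\pm$. By openness, $r\circ g\in\cR^\circ$ for general $g\in G$.
\end{proof}

\section{Proof of Theorem \ref{milnor}}
Let $M=(\PP^1)^d$, with coordinates $(s_i:t_i)$. Let $S=\bigoplus_m S_m$ be its Segre ring, so that $S_m=H^0(M,\cO(m,\dots,m))$. The monomials of $S_m$ are the lattice points of $[0,m]^d$. We call the vertices the \emph{corners} of degree $m$.

We say that some homogeneous elements \emph{generate} the part $N_m$ of a graded module $N$ if $(N/IN)_m=0$, where $I$ is the ideal they span. This is an open condition, and it is stable under extensions and quotients of $N$. A quotient of $S$ by a monomial ideal has a finite filtration by shifts of $k$ and of the Segre rings $S_\Phi$ of the faces $\Phi$ of the cube.

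In the next three lemmas, $a,c\ge0$ are fixed and $D$ is sufficiently large.

\begin{lem}\label{box}
Let $d\ge1$. There is a two-dimensional subspace $\Xi\subset S_{D-c}$, meeting the span of the corners of degree $D-c$ trivially, with the following property. The corners of degree $D$, together with any nonzero $\zeta\in\Xi$, generate $S_{2D-a}$.
\end{lem}
\begin{proof}
We may increase $a$, so assume $a\ge2$. First let $c=0$. The corners generate all monomials of $S_{2D-a}$ except those in the nonempty set
\[
C=\{m\in[0,2D-a]^d: D-a<m_i<D\text{ for some }i\}.
\]
It suffices to find $\zeta_1,\zeta_2\in S_D$ such that multiplication by $(\zeta_1,\zeta_2)$ maps $S_{D-a}$ onto $k^C\oplus k^C$.

Take $\zeta_\nu$ with indeterminate coefficients $z_{\nu,b}$, $b\in[0,D]^d$. The matrix has rows $(\nu,m)\in\{1,2\}\times C$, columns $s\in[0,D-a]^d$, and entries $z_{\nu,m-s}$. The \emph{move} $(\nu,b)$ deletes every pair consisting of a row $(\nu,m)$ and the column $m-b$ that are both still present. Suppose that a sequence of moves deletes all rows. Then the minor on the deleted columns is nonzero. Indeed, the coefficient of the top power of the first variable $z_{\nu,b}$ is, up to sign, the minor left after the first move, and we conclude by induction.

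We construct such a sequence of bounded length, where ``bounded'' means independently of $D$. Call a coordinate \emph{deep} if its distance from both ends of its range is at least a fixed positive multiple of $D$. The multiple may decrease at each move. A \emph{cell} is a set of rows specified by $\nu$, by deep values $m_i$ for $i$ in a nonempty set $I$, and by one of the intervals $[0,D-a]$, $[D,2D-a]$ for each $l\notin I$. We maintain two conditions:
\begin{itemize}
\item the remaining rows lie in boundedly many cells;
\item the deleted columns lie on boundedly many hyperplanes $s_i=v$ with $v$ deep.
\end{itemize}
Both hold at the start.

Choose a cell. For $l\notin I$, let $b_l\in\{0,D\}$ be the left end of its interval. For $i\in I$, choose $b_i=m_i/2+O(1)$ so that $s_i=m_i-b_i$ is not one of the hyperplanes. Make the move $(\nu,b)$. A row of the cell survives only if $m_l-b_l=v$ for one of the hyperplanes $s_l=v$ with $l\notin I$. The survivors therefore lie in boundedly many cells with larger $I$. A newly deleted column satisfies $D-a<s_i+b_i<D$ for some $i$. This is impossible if $b_i\in\{0,D\}$, so $i\in I$ and $s_i$ is deep. Thus both conditions persist, and the process ends after boundedly many moves.

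For general $c$, take the $\Xi$ just constructed in degree $D-c$, with a much larger value of $a$. Let $J$ and $J'$ be the ideals generated by $\zeta$ and the corners of degree $D-c$ and $D$, respectively. For a face $\Phi$, let $g_\Phi$ be the product of its corners of degree $c$. Then $g_\Phi JS_\Phi\subset J'S_\Phi$, and $S_\Phi/g_\Phi$ is filtered by shifts of $k$ and of rings of smaller faces. Induction on $\dim\Phi$ gives the claim for $J'$.
\end{proof}

\begin{lem}\label{generic}
Let $N$ be a finitely generated graded $S$-module whose support in $M$ has dimension at most $e$. Then $2^e+1$ general elements of $S_{D-c}$ generate $N_{2D-a}$.
\end{lem}
\begin{proof}
By a prime filtration we may take $N=S/\mathfrak p$. Degenerate $\mathfrak p$ under the torus to a monomial ideal. By semicontinuity we are reduced to the rings $S_\Phi$ with $\dim\Phi\le e$. For these, apply Lemma~\ref{box} in degree $D-c$; the case of a vertex is trivial.
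\end{proof}

From now on $d\ge2$, $n=2^d-1$, and $D$ is a power of $p$. Put $w=s_3\cdots s_d$ and
\[
\alpha=(ws_1)^D,\qquad\delta=(wt_1)^D,\qquad\beta=s_2^D,\qquad\gamma=t_2^D .
\]
Let $\cT$ be the union of the following two pencils of subspaces of $S_D$, where $(\lambda:\mu)\in\PP^1$:
\[
\langle\alpha\beta,\ \alpha\gamma,\ \delta(\lambda\gamma+\mu\beta)\rangle,\qquad
\langle\gamma\delta,\ \alpha\gamma,\ \beta(\lambda\alpha+\mu\delta)\rangle .
\]

\begin{lem}\label{pencil}
Let $z_1,\dots,z_{n-1}\in S_{D-c}$ be general. Then for every $T\in\cT$, the space $T$ and the $z_l$ generate $S_{2D-a}$.
\end{lem}
\begin{proof}
Fix $T$. Since $D$ is a power of $p$, a change of coordinates in one factor of $M$ turns $T$ into the span of three corners. Take the other $n-2$ corners in degree $D-c$, and add a nonzero $\zeta\in\Xi$ from Lemma~\ref{box}. As $\zeta$ varies, we obtain a complete curve in the Grassmannian $\mathrm{Gr}(n-1,S_{D-c})$ along which generation holds. Every nonzero effective divisor in a Grassmannian is ample, so the locus of failure for $T$ has codimension at least two. As $\cT$ is one-dimensional, the lemma follows.
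\end{proof}

Let $Y$ be a normal projective variety, finite and surjective over $M$, and put $R=\bigoplus_{m\ge0} H^0(Y,\cO(m))$. Let $Z_1,\dots,Z_n$ be effective Cartier divisors on $Y$, any $\kappa$ of which meet in codimension at least $\kappa$. If $d=2$, assume in addition that no component of a $Z_i$ lies in a fibre of either projection to $\PP^1$, and that $s_1t_2$ vanishes nowhere on $Z_i\cap Z_l$ for $i\ne l$. We apply Section~\ref{rel} to $W=R_D$ and $W'=R_{2D}$, embedded in $k(Y)$ by a rational trivialization of $\cO(1)$.

\begin{prop}\label{exist}
For large $D$, the set $U$ meets $\prod_iH^0(Y,\cO(D)(-Z_i))$.
\end{prop}
\begin{proof}
We proceed in three steps.

\emph{Step 1.} Let $Z\subset Y$ be an integral subvariety of dimension $e$, and let $R_Z$ be the corresponding quotient of $R$. Let $V\subset R_c^{\,n}$ be a subspace and let $N\ge2^e+1$. Suppose that
\begin{itemize}
\item[$(*)$] at each point of codimension $\kappa$ in $Z$, the values of $V$ have rank at least $N-\kappa$.
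\end{itemize}
We claim that, for fixed $a$ and large $D$, the entries of a general $x\in S_{D-c}V$ generate $(R_Z)_{2D-a}$.

Property $(*)$ passes to $N$ general elements $v_1,\dots,v_N$ of $V$. Indeed, on the locus where $V$ has rank $\mu$, their rank falls below $\min(\mu,N)$ by $\nu$ only in codimension at least $\nu$. Choose an $N\times N$ minor $g$ of the $v_l$ that is nonzero on $Z$. Take $x=\sum z_lv_l$ with general $z_l\in S_{D-c}$.

By Cramer's rule the ideal $(x)$ contains every $gz_l$. By Lemma~\ref{generic} it therefore contains $(gR_Z)_{2D-a}$. The module $R_Z/g$ is filtered by shifts of $k$ and of rings $R_{Z'}$, where $Z'$ has some codimension $\kappa\ge1$ in $Z$. On $Z'$ the $v_l$ satisfy $(*)$ with $N$ replaced by $N-\kappa\ge2^{e-\kappa}+1$. The claim follows by induction on $e$.

\emph{Step 2.} Let $\cE$ be the kernel of the sum map $\bigoplus_i\cO(-Z_i)\to\cO$. This map is surjective because $n>d$, so $\cE$ is locally free of rank $n-1$. We claim that some $x\in H^0(Y,\cE(D))$ has the following property:
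\begin{itemize}
\item[$(**)$] for every $T\in\cT$, the space $T$ and the entries $x_1,\dots,x_n$ generate $R_{2D}$.
\end{itemize}

At a point of codimension $\kappa$, the map $\cE\to\cO^n$ has rank at least $n-1-\kappa$. Fix $c$ large and choose general $v_1,\dots,v_{n-1}\in H^0(Y,\cE(c))$. As in Step 1, they satisfy the same rank bound. Their maximal minors agree up to sign; call one of them $g$. Take $x=\sum z_lv_l$ with general $z_l\in S_{D-c}$. Since $R$ is finite over $S$, Cramer's rule and Lemma~\ref{pencil} show that the ideal $(T,x)$ contains $(gR)_{2D}$ for all $T$. It remains to generate $(R/g)_{2D}$.

If $d\ge3$, then $n-1-\kappa\ge2^{d-\kappa}+1$ for $1\le\kappa\le d$. So Step 1 applies to every term of a prime filtration of $R/g$.

Let $d=2$. The Cohen--Macaulay curve $C=\{g=0\}$ is the sum of the $Z_i$ and the degeneracy divisor of $v_1,v_2$ in $\cE(c)$. Degeneracy at two given points has codimension two in the space of pairs $(v_1,v_2)$, while the fibres of the projections move in one parameter. So no component of $C$ lies in a fibre. Hence $H^1(C,\cO(D,0))=H^1(C,\cO(0,D))=0$ for large $D$. Also $(R/g)_m=H^0(C,\cO(m))$ for large $m$.

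Let $T$ belong to the first pencil, so that $T\supset\alpha\langle\beta,\gamma\rangle$. The Koszul sequence of $\beta,\gamma$ shows that $T$ generates $\alpha H^0(C,\cO(D,2D))$. This is the space of sections of $\cO_C(2D,2D)$ that vanish on the finite scheme $\Gamma=C\cap\{\alpha=0\}$. The restriction $H^0(C,\cO(D,D))\to H^0(\Gamma,\cO(D,D))$ is surjective. So it suffices that the $x_i$ have no common zero on $\Gamma$.

By a dimension count, the general matrix $(v_1,v_2)$ vanishes only on the sets $Z_i\cap Z_l$, and these miss $\Gamma$. Thus general $z_1,z_2$ work. For the second pencil, exchange the two factors of $M$ and use $\gamma$ in place of $\alpha$.

\emph{Step 3.} For large $D$, the affine space
\[
\mathcal A=\Big\{x\in\prod_iH^0(Y,\cO(D)(-Z_i)):\ \sum_ix_i=\alpha\gamma\Big\}
\]
is a nonempty torsor under $H^0(Y,\cE(D))$. Property $(**)$ is open and invariant under scaling, so by Step 2 it holds for general $x\in\mathcal A$.

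For general $x\in\mathcal A$, the entries are also linearly independent modulo $\langle\alpha\beta,\gamma\delta\rangle$. Indeed, their sum $\alpha\gamma$ is not in that space. For any other point $(\lambda_i)\in\PP^{n-1}$, the map $x\mapsto\sum\lambda_ix_i$ has rank at least $\dim S_{D-c}$, which exceeds $n+2$.

Define $r:E\to W$ by
\[
r(X_0)=\alpha\beta,\qquad r(Y_0)=\gamma\delta,\qquad r(X_i)=x_i,\qquad r(Y_i)=-\beta\delta\quad(i\ge1).
\]
Then $r\in\cR$, and $r$ is injective on $\Lambda^\pm$. If $\sigma=A_i+\langle\lambda X_i+\mu X_0\rangle$, then $\sigma^\perp=\Lambda^++\langle\lambda Y_0-\mu Y_i\rangle$. So $r(\sigma^\perp)$ contains the $x_l$ and a member of the first pencil. In the same way $\Lambda^-$ gives the second pencil. By $(**)$ the flags $A_i\subset\Lambda^\pm$ are good, and Lemma~\ref{borel} gives $x\in U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{milnor}]
It suffices to treat $n=2^d-1$ for the first assertion. The kernel of restriction to an algebraic extension is torsion. So by de Jong's theorem \cite{dJ} we may consider a symbol $\{\phi_1,\dots,\phi_n\}$ on a smooth projective variety $X$ over $k$ of dimension $d$, where the union of the supports of the $\mathrm{div}(\phi_i)$ has strict normal crossings.

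Suppose first that no two of the $\mathrm{div}(\phi_i)$ have a common component. Choose a finite map $X\to\PP^d$, and let $M\to\mathrm{Sym}^d\PP^1=\PP^d$ be the quotient map. Let $Y$ be the normalization of a $d$-dimensional component of $X\times_{\PP^d}M$. Let $Z_i^0$ and $Z_i^1$ be the pullbacks to $Y$ of the divisors of zeros and of poles of $\phi_i$. Each tuple $(Z_i^{\epsilon_i})$ satisfies the hypotheses of Proposition~\ref{exist}. For $d=2$ we achieve this by moving $X\to\PP^2$ by a general element of $\mathrm{PGL}_3$ and choosing general coordinates on $M$.

Take $D$ large and general sections $x_i^1\in H^0(Y,\cO(D)(-Z_i^1))$, and put $x_i^0=\phi_ix_i^1$. Since $U$ is open, all $2^n$ tuples $(x_i^{\epsilon_i})$ lie in $U$. By Proposition~\ref{closure} the symbol is torsion.

In general, identify $k(X)^\times\otimes\Q$ with the space of principal $\Q$-divisors. We use induction on the least $e$ such that each of $\phi_{e+1},\dots,\phi_n$ shares no component with any other entry. The case $e=0$ has been treated.

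For each component $Z$ of $\phi_1,\dots,\phi_e$ and each $l\le e$, choose a divisor $m_l(Z)$ linearly equivalent to $Z$. We take it to be a difference of new general very ample divisors, so that normal crossings are preserved. Extend $m_l$ linearly. By antisymmetry, the element
\[
\sum_{\pi\in\mathfrak S_e}\mathrm{sgn}(\pi)\{(1-m_1)\phi_{\pi(1)},\dots,(1-m_e)\phi_{\pi(e)},\phi_{e+1},\dots,\phi_n\}
\]
is a combination of symbols $\{(1-m_1)Z_1,\dots,(1-m_e)Z_e,\phi_{e+1},\dots,\phi_n\}$ with distinct components $Z_l$. These vanish by the case already treated. On the other hand, the element equals $e!\{\phi_1,\dots,\phi_n\}$ plus symbols with smaller $e$. This proves the first assertion.

The torsion subgroup of $K_n^M(F)$ is a quotient of $H^{n-1}(F,\Q/\Z(n))$. For $d\ge3$ we have $n-1>d+1$, so this group is zero by \eqref{cd} below.
\end{proof}

\section{Motivic cohomology of function fields}\label{fields}
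Put $N_n^u(A)=H^{n-u}(A,\Q(n))$ and $K_n(A)=K_n^M(A)\otimes\Q$. Let $L$ be an algebraically closed field, and let $\cO_t$ be the semilocal ring of the simplex $\Delta^t_L$ at its vertices. We use three known facts.
\begin{enumerate}
\item[(a)] For $n\ge1$, the total complex of $\Q(n)(\cO_\bullet)$ is acyclic \cite[\S2]{Su}.
\item[(b)] $N_n^u(\cO_t)=0$ for $u<0$, and $N_n^0(\cO_t)=K_n(\cO_t)$ \cite{Ke,KM}. The ring $K_*(\cO_t)$ is generated by $K_1(\cO_t)$, with quadratic relations.
\item[(c)] $N_n^u(\cO_t)$ injects into $N_n^u(L(\Delta^t))$. An element without residues along the divisors of $\Delta^t_L$ comes from $N_n^u(L)$ \cite{Vo}.
\end{enumerate}
By (a) and (b), for $n\ge1$ there is a first quadrant spectral sequence
\begin{equation}\label{ss}
E^2_{t,u}=H_t(N_n^u(\cO_\bullet))\Longrightarrow0 .
\end{equation}
In particular $H_0$ and $H_1$ of $K_n(\cO_\bullet)$ vanish, and $K_1(\cO_\bullet)$ is acyclic.

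\begin{lem}\label{dec}
Let $u\ge1$ and $n\ge3$. We have $N_n^u(L)=L^\times\cdot N^u_{n-1}(L)$ in each of the following cases.
\begin{enumerate}
\item $N_{n-1}^{u-e}(F)=0$ for all $1\le e\le u$ and all $F$ of transcendence degree $e$ over $L$.
\item $u=1$ and $K_{n-2}(L)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x$ be the coordinate on $\Delta^1$. By (c), each element of $N_n^u(\cO_1)$ has the form $\zeta+\sum_{c\ne0,1}(x-c)\cdot\zeta_c$, with $\zeta\in N^u_n(L)$ and $\zeta_c\in N^u_{n-1}(L)$. The difference of its values at the two vertices lies in $L^\times\cdot N^u_{n-1}(L)$. So it suffices to show that $E^2_{0,u}=0$. By \eqref{ss}, this follows if $E^2_{t,u+1-t}=0$ for $2\le t\le u+1$.

In case (1), all residues of elements of $N_n^{u+1-t}(\cO_t)$ vanish. These elements are constant by (c), hence degenerate.

In case (2) we need $H_2(K_n(\cO_\bullet))=0$. Omit $\cO_\bullet$ from the notation, and let $B$ be the kernel of $K_1\otimes K_1\to K_2$. By (b) there is an exact sequence of simplicial vector spaces
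\[
0\to B'\to K_{n-2}\otimes B\to K_{n-1}\otimes K_1\to K_n\to0,
\]
which defines $B'$. By the Eilenberg--Zilber theorem, $K_{n-1}\otimes K_1$ is acyclic and $H_1(K_{n-2}\otimes B)=0$. So $H_2(K_n)$ injects into $H_0(B')$. The latter is zero, because $K_{n-2}(L)=0$ and hence $B'$ vanishes in simplicial degree zero.
\end{proof}

\begin{prop}\label{van}
Let $F$ have transcendence degree $d\ge2$ over $\F_p$. Then $N_n^u(F)=0$ for $n\ge\mu(d,u)$, where
\[
\mu(d,0)=2^d-1,\qquad\mu(d,u)=3\cdot2^{d+u-1}-2^d-u\quad(u\ge1).
\]
\end{prop}
\begin{proof}
By transfers we may assume that $F=L$ is algebraically closed. The case $u=0$ is Theorem~\ref{milnor}. Put $\nu=2^d-1$. Suppose that $N_n^u(L)=L^\times\cdot N^u_{n-1}(L)$ for all $n>m$. Then $N_n^u(L)=K_\nu(L)\cdot N^u_{n-\nu}(L)=0$ for $n\ge m+\nu$.

For $u=1$, Lemma~\ref{dec}(2) allows $m=\nu+1$, and $2\nu+1=\mu(d,1)$. For $u\ge2$ we use induction on $u$. Lemma~\ref{dec}(1) allows
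\[
m=\max_{1\le e\le u}\mu(d+e,u-e)=\mu(d+1,u-1),
\]
and then $m+\nu=\mu(d,u)$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Let $X_{(d)}$ be the set of points of $X$ whose closure has dimension $d$. For $A=\Z$, $\Q$ or $\Q/\Z$, localization gives the spectral sequence
\begin{equation}\label{niveau}
E^1_{d,i-d}=\bigoplus_{x\in X_{(d)}}H^{2d-i}(\kappa(x),A(d-j))\Longrightarrow H_i^\BM(X,A(j)).
\end{equation}

We recall the following facts, in which $m\ge1$.
\begin{itemize}
\item If $F$ has transcendence degree $d\le1$ over $\F_p$ and $n>d$, then $H^*(F,\Q(n))=0$. This is due to Quillen and Harder; see \cite[\S2]{Ko}.
\item For a finite field $\kappa$, the group $G(\kappa)=H^1(\kappa,\Z(m))$ is cyclic of order $|\kappa|^m-1$, and $H^a(\kappa,\Z(m))=0$ for $a\ge2$. The norm identifies $G(\kappa)$ with the Galois coinvariants of $G(\kappa')$, for any finite extension $\kappa'/\kappa$ \cite[Lemmas 2.5, 2.7]{KY}, \cite[Lemma 2.1]{Ko}.
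\item $H_{-1}^\BM(C,\Z(-m))=0$ for a smooth affine curve $C$ over a finite field \cite[Lemmas 2.2, 2.4]{KY}.
\end{itemize}
Moreover, let $F$ have any transcendence degree $d$ over $\F_p$. By \cite{GL1,GL2} and the bound $d+1$ on its cohomological dimension,
\begin{equation}\label{cd}
H^a(F,\Q/\Z(n))=0\qquad\text{for }n>d\text{ and }a>d+1 .
\end{equation}

The next lemma holds in every negative weight.

\begin{lem}\label{tors}
Let $X$ be connected and $j\le-1$. Then $H_i^\BM(X,\Z(j))$ is torsion free for $i\le-2$. The torsion subgroup of $H_{-1}^\BM(X,\Z(j))$ is zero if $X$ is not proper. If $X$ is proper, it maps isomorphically onto $G(\cO(X_{\rm red}))$, and it is the image of $G(\kappa(x))$ for any closed point $x$. Here $m=-j$.
\end{lem}
\begin{proof}
By the facts above, $H^a(F,\Q/\Z(d+m))=0$ for $a\ge2d$, unless $d=a=0$. So \eqref{niveau} shows that $H_i^\BM(X,\Q/\Z(j))=0$ for $i\le-1$, and that $H_0^\BM(X,\Q/\Z(j))$ is generated by closed points. This proves the first assertion. It also shows that the torsion subgroup of $H_{-1}^\BM(X,\Z(j))$ is generated by the images of the $G(\kappa(x))$.

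Let $C$ be a smooth geometrically connected curve over a finite field $\kappa'$. All rational points of $C$ induce the same map $G(\kappa')\to H_{-1}^\BM(C,\Z(j))$. Indeed, the target is zero if $C$ is affine. If $C$ is proper, the map is surjective by localization, so it is inverse to the pushforward to $\Spec\kappa'$.

Let $T$ be a nonempty finite set of closed points of $X$. Any two points of $T(k)$ in the same connected component of $X_k$ are joined by a chain of smooth connected curves finite over $X_k$. If $X$ is not proper, each point of $T(k)$ is joined in this way to an affine curve. Choose a finite field $\kappa'$ over which all these points and curves are defined.

The map $\bigoplus_{T(\kappa')}G(\kappa')\to H_{-1}^\BM(X,\Z(j))$ has the same image as $\bigoplus_{x\in T}G(\kappa(x))$. It is zero if $X$ is not proper. If $X$ is proper, it factors through the Galois coinvariants of $\bigoplus_{\pi_0(X_k)}G(\kappa')$. The norm identifies these coinvariants with $G(\cO(X_{\rm red}))$. So the image maps isomorphically onto that group, whatever $T$ is.
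\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{tors} it suffices to show that $H_i^\BM(X,\Q(j))=0$. Put $r=i-j$ and $s=i-2j$. The terms of total degree $i$ in \eqref{niveau} are sums of groups $N_n^u(\kappa(x))$ with $n=d-j>d$ and $u=r-d$. Note that $n+u=s$.

These terms vanish for $d\le1$ and for $d>r$. Let $2\le d\le r$. If $u\ge1$, then \eqref{range} gives
\[
s\ge3\cdot2^{r-1}-4\ge\mu(d,u)+u .
\]
If $u=0$, we need $s\ge2^r-1$. This follows from \eqref{range} when $r\ge3$, and from $s=r-j\ge3$ when $r=2$. In all cases Proposition~\ref{van} applies.
\end{proof}

\section{Schemes over the integers}
For $X$ of finite type over $\Z$, Borel--Moore motivic homology is the Zariski hyperhomology of Bloch's complex, indexed by Krull dimension. The spectral sequence \eqref{niveau} remains valid \cite{Le,Ge}.

\begin{proof}[Proof of Theorem~\ref{arith}]
Let $m=-j\in\{1,2\}$. We first show that every closed point contributes zero to $H_{-1}^\BM(X,\Z(j))$.

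For a number field $K$, the residue map $K_{2m}(K)\to\bigoplus_vK_{2m-1}(\kappa(v))$ on Quillen $K$-groups is surjective, by Soul\'e's theorem \cite[Theorem V.6.8]{We}. We have $H^0(K,\Z(2))=0$, and the motivic spectral sequence is compatible with localization \cite{Le}. Hence $H^2(K,\Z(m+1))\to\bigoplus_vG(\kappa(v))$ is surjective. Every closed point of an irreducible component that is flat over $\Z$ lies on a horizontal curve, and so contributes zero. On a vertical component all closed points have the same image, by Lemma~\ref{tors}. Since $X$ is connected and has a flat component, the assertion follows.

For $m=1$, there are no other terms of total degree $-1$ in \eqref{niveau}. For $m=2$ we obtain
\[
H_{-1}^\BM(X,\Z(-2))=\operatorname{Coker}\Big(\bigoplus_{y\in X_{(2)}}K_4^M(\kappa(y))\to\bigoplus_{x\in X_{(1)}}K_3^M(\kappa(x))\Big).
\]
Let $\mathrm R$ be the field of real algebraic numbers. By Bass and Tate \cite{BT}, $K_3^M$ of a global field is $(\Z/2)^{r_1}$, detected by signs. So the target is the $\F_2$-vector space with basis $X(\mathrm R)$.

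Let $C$ be a smooth curve finite over $X_\Q$. The differential sends $\{f_1,\dots,f_4\}\in K_4^M(\Q(C))$ to the image of the mod $2$ boundary of the set $\{f_1<0,\dots,f_4<0\}\subset C(\mathrm R)$. The field $\Q(C)$ has virtual cohomological dimension at most $3$. So the signature maps $K_4^M(\Q(C))/2=H^4(\Q(C),\Z/2)$ onto the continuous $\Z/2$-valued functions on its space of orderings \cite[\S7]{Sc}. These functions correspond to the semialgebraic subsets of $C(\mathrm R)$, modulo finite sets.

The relations in the cokernel are therefore the boundaries of all semialgebraic arcs closed in $X(\mathrm R)$. Any two points of one semialgebraic component are joined by a path. A component that is not complete contains an arc with only one endpoint, by curve selection. On a complete component, every boundary has an even number of points. Thus the cokernel has a basis indexed by the complete components, and these correspond to the compact components of $X(\mathbb R)$.
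\end{proof}

\section{The remaining cases}\label{rest}
Parshin's conjecture predicts the conclusion of Theorem~\ref{main} for all $i,j\le-1$ \cite[Proposition 4.1]{KY}. We have not proved this, nor the bound $n>d$ of Bass and Tate when $d\ge3$. The number $2^d-1$ enters because regularity asks $n+2$ elements of $W$ to generate $W'$, whose dimension is about $2^d\dim W$.

For the first missing case, $(i,j)=(-1,-4)$, the argument of \cite{KY} needs Parshin's conjecture for threefolds. Surfaces now suffice.

\begin{prop}
Suppose that $H^5(F,\Q(6))=0$ for every field $F$ of transcendence degree two over $\F_p$. Then the conclusion of Theorem~\ref{main} holds for $(i,j)=(-1,-4)$. The hypothesis follows from Parshin's conjecture for surfaces.
\end{prop}
\begin{proof}
The only rational terms of total degree $-1$ in \eqref{niveau} that can be nonzero are $H^5(\kappa(x),\Q(6))$ for $d=2$ and $K_7^M(\kappa(x))\otimes\Q$ for $d=3$. The latter vanishes by Theorem~\ref{milnor}. Now apply Lemma~\ref{tors}.

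For a smooth projective surface $S$ with function field $F$, localization and the vanishing in transcendence degree at most one give $H^5(S,\Q(6))\cong H^5(F,\Q(6))$. This proves the last assertion.
\end{proof}

\end{document}
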